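\documentclass[11pt]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,float,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rad}{\operatorname{rad}}
\newcommand{\Ot}{\widetilde{\mathcal O}}

\title[Subquadratic Sampling of Ill-Conditioned Targets]{Kinetic Sampling of Ill-Conditioned Log-Concave Densities with $\Ot(n^{3/2})$ Gradient Evaluations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

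\begin{abstract}
Convergence rates of kinetic Langevin integrators for $M$-$\nabla$Lipschitz, $m$-convex potentials deteriorate polynomially in the condition number $M/m$. In this article we remove this dependence at a cost which is subquadratic in the dimension $n$. Any such density with a Lipschitz Hessian can be sampled from a cold start, to total variation error $\varepsilon$, with $\Ot(n^{3/2})$ evaluations of the potential and its gradient. The condition number, the Lipschitz constant of the Hessian and $1/\varepsilon$ enter only through logarithms, and the target need not be well conditioned in any coordinates. The method never estimates a covariance matrix. It learns a mass matrix from polylogarithmically many samples, and draws these samples with an exactly simulated kinetic process whose entropy contracts at the ballistic rate.
\end{abstract}

\maketitle

\section{Introduction}

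Densities $\pi\propto e^{-U}$ on $\R^n$ which arise in Bayesian inference and molecular dynamics often have widely separated length scales. A standard way of sampling them is to discretize kinetic Langevin dynamics,
\[
dX_t=V_t\,dt,\qquad Q\,dV_t=-\nabla U(X_t)\,dt-\gamma QV_t\,dt+\sqrt{2\gamma}\,Q^{1/2}dW_t ,
\]
with friction $\gamma$ and mass matrix $Q$. For $Q=I$ and $mI\preceq\nabla^2U\preceq MI$, Leimkuhler, Paulin and Whalley \cite{LPW} obtain Wasserstein contraction rates of order $1/\kappa$ per step for eight integrators, where $\kappa=M/m$. Later kinetic methods have a cost proportional to $\sqrt\kappa$ \cite{CCLZ,LuLuo,YGC}, and for $\kappa=2$ the cost is subpolynomial in $n$ \cite{OAI}. None of these bounds is useful when $\kappa$ is very large.

In optimization this regime is understood, since cutting-plane methods need $\Ot(n)$ gradients and depend only logarithmically on $\kappa$ \cite{Vaidya}. In sampling, the usual remedy is to estimate the covariance of $\pi$ and to use its inverse as the mass matrix. This takes about $n$ samples. If some linear change of variables makes $U$ well conditioned then the samples are cheap, and Hofgard and Lindsey \cite{HL} obtain a total cost of $\Ot(n^{4/3})$. In general no such change of variables exists, as a smoothed polytope shows. For general targets the best bound we know of is the $\Ot(n^3)$ function evaluations of Liu, Peng, Stepin and Tang \cite{LPST}, which builds on \cite{CV,JLLV}. This corresponds to $n^2$ gradients even if each gradient is credited with $n$ function values. It is also shown in \cite{LPST} that about $n^3$ function values are necessary for isotropic rounding. The smaller cold-start cost of \cite{KV} is for targets which are already nearly isotropic.

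The aim of this article is to go below $n^2$. We show that $\Ot(n^{3/2})$ gradient evaluations suffice, see Table \ref{T:results}. We do not reach the lower bound of order $n$, which holds up to logarithms for ill-conditioned Gaussians \cite{Chewi}.

\begin{table}[H]
\centering
\small
\begin{tabular}{|c|c|c|}
\hline
Reference & cost, up to logarithms & additional requirement\\
\hline
\cite{LuLuo} & $\sqrt\kappa\,n$ gradients & none\\
\cite{CCLZ,YGC} & $\sqrt\kappa\,n^{1/4}$ gradients & warm start\\
\cite{HL} & $n^{4/3}$ gradients & well conditioned in some coordinates\\
\cite{KV} & $n^{5/2}$ function values & nearly isotropic\\
\cite{LPST} & $n^{3}$ function values & none\\
Theorem \ref{T:main} & $n^{3/2}$ gradients & Lipschitz Hessian\\
\hline
\end{tabular}
\caption{The cost of one sample. The results of \cite{KV,LPST} also cover nonsmooth potentials. In Theorem \ref{T:main} the Lipschitz constant of the Hessian appears only inside a logarithm.}
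\label{T:results}
\end{table}

Our main contribution is the construction of the mass matrix. It uses Hessians of a Moreau envelope, evaluated at averages of a few samples, and its analysis relies on the Stein kernel bound of Milman \cite{Milman}. The sampler which accompanies it combines known ideas. Reflected kinetic motion in the epigraph of the potential is used from a warm start in \cite{LPST}. The collision rule is that of forward event-chain Monte Carlo \cite{MDS}, whose benefit away from equilibrium is studied in \cite{ABKR}. We bound the entropy through the second time derivative of the Wasserstein distance. This is the method of Mitra, Srinivasan, Wang and Wibisono \cite{MSWW} for Hamiltonian flow, see also \cite{BR,Lu,MW}, which we extend to a process with collisions.

\section{Assumptions and definitions}

\subsection{Assumptions on the potential}

\begin{assumption}\label{A}
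There are known constants $0<m\le M$ and $M_1$ such that, for all $x,y\in\R^n$,
\[
mI\preceq\nabla^2U(x)\preceq MI,\qquad \|\nabla^2U(x)-\nabla^2U(y)\|\le M_1|x-y| .
\]
We are given a point $x_0$ with $U(x_0)\le\min U+n$.
\end{assumption}

Such a point can be found with $\Ot(n)$ gradients by a cutting-plane method. A \emph{query} at $x$ returns $U(x)$ and $\nabla U(x)$, and arithmetic is exact. For an accuracy $\varepsilon\in(0,1)$ we set
\[
\kappa=M/m,\qquad \ell=2+\log\big(n\kappa(1+M_1m^{-3/2})/\varepsilon\big).
\]
By translating, rescaling and adding a constant we arrange that
\[
x_0=0,\qquad m=1,\qquad U(0)=n,\qquad U\ge0 .
\]
The letter $C$ denotes absolute constants, and $\|\cdot\|_{L^k}$ is the $L^k$ norm of a random variable.

Let $V\ge0$ be convex, with $V(0)=n$ and $\nabla^2V\preceq LI$, and let $\mu\propto e^{-V}$. We will repeatedly use
\begin{equation}\label{e:basic}
\E_\mu e^{V/2}\le e^{2n},\qquad V(x)\le2n+L|x|^2,\qquad |x|^2\le4(U(x)+n).
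\end{equation}
The first bound follows by integrating $e^{-V(x)/2}\le e^{n/2}e^{-V(x/2)}$. The second follows from $|\nabla V(0)|^2\le2Ln$, and the third from $0\le U(x/2)\le\frac12(U(x)+n)-\frac18|x|^2$.

The parameters of the method are
\begin{gather*}
K=\lceil\log_2\kappa\rceil+1,\quad p=\lceil C_1\ell\rceil,\quad N=\lceil C_1\ell^3\rceil,\quad r=C_1\sqrt\ell,\quad \beta=C_1n\ell,\\
\sigma^2=C_2n\ell^8,\qquad \delta=e^{-C_2\ell},\qquad S=C_3n\ell,
\end{gather*}
where $C_1,C_2,C_3$ are large absolute constants chosen in this order. We write $C'$ for constants which may depend on $C_1$, but not on $C_2$ or $C_3$.

\subsection{Modified Euclidean Norms}\label{s:norms}
For $Q\succ0$ let $\|x\|_Q^2=x^TQx$. With each mass matrix $Q$ we associate
\[
q_Q(x)=\frac{\|x\|_Q^2}{2\sigma^2},\qquad \mu_Q\propto e^{-U-q_Q},\qquad \Gamma(Q)=\E_\pi q_Q .
\]

\begin{definition}
The matrix $Q$ is \emph{admissible} if $(9\beta)^{-1}I\preceq Q\preceq\kappa\sigma^2I$ and there is a point $\bar x$ such that $U+q_Q\le2\beta$ on $\{x:\|x-\bar x\|_Q\le1\}$.
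\end{definition}

The algorithm never needs to know $\bar x$. By \eqref{e:basic}, $Q=\kappa I$ is admissible with $\bar x=0$.

Let $\mathcal L=\{U\le\beta\}$ and let $B$ be the Euclidean unit ball, so that $\kappa^{-1/2}B\subset\mathcal L$. For $A\succeq0$, let $\rad(A)$ be the least $t$ such that a translate of $t\mathcal L$ contains $A^{1/2}B$. This quantity is monotone in $A$. Since $\mathcal L$ is convex and $(A+A')^{1/2}B\subset A^{1/2}B+A'^{1/2}B$,
\begin{equation}\label{e:rad}
\rad(t^2A)=t\rad(A),\qquad\rad(A+A')\le\rad(A)+\rad(A').
\end{equation}

\subsection{Wasserstein Distance and Entropy}
We write $\mathcal W_2$ for the Euclidean $2$-Wasserstein distance, $\KL$ for relative entropy and $\Ent(\rho)=-\int\rho\log\rho$ for differential entropy. We use the entropy inequality $\E_\rho\psi\le\KL(\rho|\mu)+\log\E_\mu e^\psi$ and the following standard facts, see \cite{Villani}.

\begin{proposition}[Kantorovich, Brenier, McCann]\label{P:OT}
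Let $\nu$ have a bounded density supported in a compact convex set $\mathcal D$. For a square integrable $Z$, let $\mathcal M(Z)$ be the supremum of $\E[Z\cdot Y]$ over couplings with $Y\sim\nu$. Then $\mathcal M$ is a convex function of the random variable $Z$, and $\mathcal M(Z)\le\E\varphi(Z)+\E_\nu\varphi^*$ for every convex $\varphi$. If $Z$ has a positive bounded density, equality holds for some $\varphi$ with $\nabla\varphi(Z)\sim\nu$. The almost everywhere defined Hessian of this $\varphi$ satisfies $\E\log\det\nabla^2\varphi(Z)=\Ent(\nu)-\Ent(Z)$.
\end{proposition}

\subsection{Stein Kernels}
The Poincar\'e bound below is the Kannan--Lov\'asz--Simonovits theorem \cite{BK,BKL,SZ}. The kernel is that of Fathi \cite{Fathi}, and the bound on its second moment is due to Milman.

\begin{proposition}[{\cite[Section 1 and Appendix B]{Milman}}]\label{P:Stein}
Let $X$ be log-concave with mean zero and identity covariance. Its Poincar\'e constant is at most $161$. There is a field $\tau$ of symmetric positive semidefinite matrices such that
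\[
\E[X\psi(X)]=\E[\tau(X)\nabla\psi(X)],\qquad\E\tau(X)=I,\qquad\E\tau(X)^2\preceq161\,I
\]
for all $\psi\in C_c^\infty$, and hence by approximation for all Lipschitz $\psi\in C^1$.
\end{proposition}

We also use Borell's lemma. For log-concave $X$ and any norm, it states that $\|X\|$ exceeds $t(\E\|X\|^2)^{1/2}$ with probability at most $2e^{-t/C}$.

\section{Proof Strategy}

If $Q$ is admissible, a level set of the potential contains a unit ball of $\|\cdot\|_Q$. A virial identity then shows that a particle of mass $Q$ hits the graph of the potential $\Ot(n)$ times per unit time. The entropy relative to $\mu_Q$ contracts in a time of order $\sigma$. One sample of $\mu_Q$ therefore costs $\Ot(n\sigma)=\Ot(n^{3/2})$ queries.

It remains to find an admissible $Q$ for which $\Gamma(Q)$ is small, since $\mu_Q$ is then close to $\pi$. We construct a random map $Q\mapsto Q^+$ which preserves admissibility and contracts $\Gamma$. The matrix $Q^+$ is built from averaged Hessians $\bar H$ of a convex function. Let $\Sigma$ be the covariance of $\mu_Q$. The key estimate is that, for differences $z$ of points of $\mathcal L$,
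\begin{equation}\label{e:key}
z^T\bar Hz\le\Ot(n)\,|\Sigma^{-1/2}z| .
\end{equation}
The right-hand side is linear in $|\Sigma^{-1/2}z|$. Now $\mu_Q$ can be transported to $\pi$ by displacements with $\E|\Sigma^{-1/2}z|\le C(1+\Gamma(Q))$. This leads to $\Gamma(Q^+)\le\Ot(n/\sigma^2)(1+\Gamma(Q))$, which is a contraction once $\sigma^2$ is slightly larger than $n$.

\section{Numerical Schemes}

\subsection{The collision integrator}\label{s:coll}
This scheme samples $\mu\propto e^{-V}$, where
\begin{equation}\label{e:V}
V(x)=f(x)+\frac{|x|^2}{2\sigma^2},\quad f\ge0\text{ is convex and }C^2,\quad V(0)=n,\quad\nabla^2V\preceq LI .
\end{equation}
We apply it to $\mu_Q$ in the coordinates $Q^{1/2}x$, which amounts to using the mass matrix $Q$.

We add a height coordinate and write $z=(x,\xi)\in\R^{n+1}$. The graph of $V/S$ is turned into a steep wall
\[
F(z)=\Lambda\,(V(x)-S\xi)_+,\qquad\Lambda=(S/\delta)^4,
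\]
with the convention that $\nabla F=0$ where $F=0$. Let $\tilde\nu\propto e^{-S\xi-F(z)}$. Under $\tilde\nu$, the position $x$ has law $\mu$. The gap $\eta=S\xi-V(x)$ is independent of $x$, with density proportional to $e^{-\eta-\Lambda\eta_-}$.

Between collisions the particle falls freely,
\[
\dot z=v,\qquad\dot v=-(0,\dots,0,S).
\]
Collisions occur at rate $(v\cdot\nabla F(z))_+$. At a collision we put $u=\nabla F/|\nabla F|$, draw $R>0$ with density $Re^{-R^2/2}$, and update
\[
v\to v-(v\cdot u+R)u .
\]
One \emph{iteration} starts from a position $x$. It draws a fresh gap $\eta$ and a fresh velocity $v\sim\mathcal N(0,I_{n+1})$. It then runs the process for a random time with density $2(T-t)/T^2$ on $[0,T]$, where $T=8\sigma$, and returns the final $x$. The integrator starts from $\mathcal N(0,I/(2L))$ and performs $\lceil4\log(S/\delta^2)\rceil$ iterations. The collision times are simulated exactly, as explained in Section \ref{s:cost}.

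\subsection{The mass matrix update}\label{s:update}
For $P\succ0$ and $y\in\R^n$, let $(a,b)$ minimize
\begin{equation}\label{e:prox}
U(a)+U(b)+\tfrac12\|y-a+b\|_P^2 ,
\end{equation}
and define
\[
H_P(y)=\big(P^{-1}+\nabla^2U(a)^{-1}+\nabla^2U(b)^{-1}\big)^{-1}.
\]
This is the Hessian in $y$ of the minimum value of \eqref{e:prox}. Given $Q$, a \emph{$P$-probe} is a point
\begin{equation}\label{e:probe}
y=\frac1{2p}\sum_{i=1}^p(X_i-X_i')+P^{-1/2}G,
\end{equation}
where $X_i,X_i'\sim\mu_Q$ and $G\sim\mathcal N(0,I)$ are fresh and independent. The update is as follows.
\begin{itemize}
\item Set $P_0=I$.
\item For $k=0,\dots,K-1$, draw $N$ independent $P_k$-probes $y_j$ and set
\[
P_{k+1}=P_k+\frac{14}N\sum_{j=1}^NH_{P_k}(y_j),
\]
with the matrices computed to the accuracy given in Section \ref{s:emp}.
\item Draw a fresh $c\sim\mu_Q$ and return $Q^+=r^2(P_K^{-1}+cc^T)^{-1}$.
\end{itemize}

\subsection{The complete sampler}\label{s:full}
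Start from $Q=\kappa I$ and apply the update $K$ times. With the final $Q$, draw $x\sim\mu_Q$ and accept it with probability $\min\{1,e^{q_Q(x)-1}\}$. Make at most $p$ attempts and return the first accepted point. All samples of $\mu_Q$ are produced by the collision integrator. We also impose a cap on the total number of queries, specified in Section \ref{s:main}. Any procedure which ends without an output returns $0$.

\section{Convergence Rates}

\begin{theorem}\label{T:main}
Under Assumption \ref{A}, the law of the output of the sampler in Section \ref{s:full} is within $\varepsilon$ of $\pi$ in total variation. The expected number of queries is at most $Cn^{3/2}\ell^{14}$.
\end{theorem}

This follows from two contraction estimates. The first holds for general values of $\sigma$, $\delta$ and $S$.

\begin{theorem}\label{T:kin}
There is an absolute constant $C_0$ with the following property. Let $V$ satisfy \eqref{e:V} with $\sigma,L\ge1$, let $\delta\in(0,1/2)$, and let $S\ge C_0n\log(eL\sigma/\delta)$. Suppose that $V\le S/2$ on some ball of radius one. Then the laws $\rho_k$ of the successive iterates of the collision integrator satisfy
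\[
\KL(\rho_{k+1}|\mu)\le\tfrac34\KL(\rho_k|\mu)+\tfrac14\delta^2 .
\]
The integrator can be implemented with total variation error at most $2\delta$, using at most $C\sigma S\log^3(\sigma SL/\delta)$ queries in expectation.
\end{theorem}

\begin{theorem}\label{T:mass}
Let $Q$ be admissible and run the update with exact samples of $\mu_Q$. With probability at least $1-e^{-5\ell}$, the matrix $Q^+$ is admissible and
\[
\Gamma(Q^+)\le\frac{C'}{C_2\ell^2}\,\big(1+\Gamma(Q)\big).
\]
The update uses at most $C'\ell^5$ samples and, in expectation, at most $C'n\ell^5$ further queries.
\end{theorem}

\begin{remark}
The constant $M_1$ is used only to evaluate $H_P$ from gradients. The work between queries is polynomial in $n$ and $\ell$. We have not tried to optimize the powers of $\ell$.
\end{remark}

\section{Proof of Theorem \ref{T:kin}}

\subsection{Invariance and moment bounds}\label{s:mom}
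Let $\mathcal H=S\xi+F+\frac12|v|^2$. We claim that $\Pi\propto e^{-\mathcal H}$ is invariant. A path on $[0,t]$ with finitely many collisions is described by its initial state, its collision times and the draws $R_i$. Let $R_i'=v\cdot u$ be the incoming normal speeds. For the process started from $\Pi$, the path has density proportional to
\[
\exp\Big(-\mathcal H_0-\int_0^t(\dot F)_+\Big)\prod_i|\nabla F(z_{t_i})|\,R_i'R_i\,e^{-R_i^2/2}.
\]
Since $\mathcal H_t-\mathcal H_0=\int_0^t\dot F+\frac12\sum_i(R_i^2-R_i'^2)$, this expression is unchanged when time and velocities are reversed. The reversal preserves Lebesgue measure, as it is composed of free flights and exchanges of $R_i$ with $R_i'$. Hence the law at time $t$, restricted to paths with finitely many collisions, is at most $\Pi$. The expected number of collisions is then at most $t\,\E_\Pi(v\cdot\nabla F)_+<\infty$. So there is no explosion, and $\Pi$ is invariant.

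By \eqref{e:basic} and $\int e^{-V}\le(2\pi\sigma^2)^{n/2}$, the initial Gaussian has density at most $e^{2n}(2L\sigma^2)^{n/2}\le e^{S/8}$ with respect to $\mu$. By invariance, the law of $(z_t,v_t)$ is at most $e^{S/8}\Pi$ at every time $t\le T$ of every iteration. Under $\Pi$, each of $V$, $|\eta|$ and $|v|^2$ exceeds $s$ with probability at most $e^{Cn-s/4}$. Therefore
\begin{equation}\label{e:mom}
\|v_t\|_{L^4}\le C\sqrt S,\qquad\|\xi_t\|_{L^4}\le C,\qquad\|z_t\|_{L^4}\le C\sigma\sqrt S .
\end{equation}

Let $\mathcal D=\{V(x)\le S\xi\le S\}$, which is compact and convex, and let $\nu=\tilde\nu(\,\cdot\,|\mathcal D)$. A fresh gap is negative with probability $1/\Lambda$, and $\tilde\nu(\xi>1)\le2e^{2n-S/2}$ by \eqref{e:basic}. Consequently, both under $\tilde\nu$ and at the start of each iteration, the complement of $\mathcal D$ has probability at most
\[
\iota:=\Lambda^{-1}+e^{-S/4}.
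\]

\subsection{The Wasserstein estimate}
Fix one iteration. Write $D_t=\KL(x_t|\mu)$ and $w(t)=\frac12\mathcal W_2^2(z_t,\nu)$, where we identify random variables with their laws.

\begin{proposition}\label{P:vir}
We have
\[
w(T)\le w(0)+\int_0^T(T-t)\,(2D_0-3D_t+C\iota)\,dt .
\]
\end{proposition}

\begin{proof}
Fix $\zeta>0$ and an independent standard Gaussian $G$. Put $\mathsf m(t)=\mathcal M(z_t+\zeta G)$ and
\[
w_\zeta(t)=\tfrac12\mathcal W_2^2(z_t+\zeta G,\nu)=\tfrac12\E|z_t|^2-\mathsf m(t)+\text{constant}.
\]
Let $\varphi_t$ be the optimal potential of Proposition \ref{P:OT} for $z_t+\zeta G$, and let $\phi_t=\E\varphi_t(\cdot+\zeta G)$. Then $\phi_t$ is convex, $\nabla\phi_t$ takes values in $\mathcal D$, and $\E\nabla\phi_t(z_t)=\E_\nu z$. Its second and third derivatives are bounded uniformly in $t$. The distributional Hessian of $\varphi_t$ dominates its almost everywhere Hessian, and $\log\det$ is concave, so
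\begin{equation}\label{e:logdet}
\E\log\det\nabla^2\phi_t(z_t)\ge\Ent(\nu)-\Ent(z_t+\zeta G).
\end{equation}

Write $\Delta\psi=\psi(t+s)+\psi(t-s)-2\psi(t)$ for small $s>0$, and let $\phi_\pm=\phi_{t\pm s}$. Let $\bar v$ and $\Theta$ be the conditional mean and covariance of $v_t$ given $z_t$. Convexity of $\mathcal M$ gives $2\mathsf m(t)\le\sum_\pm\mathcal M(z_t\pm s\bar v+\zeta G)$. We bound the right-hand side using the potentials $\varphi_{t\pm s}$, and find
\begin{equation}\label{e:dm}
\Delta\mathsf m\ge\sum_\pm\E\big[\phi_\pm(z_{t\pm s})-\phi_\pm(z_t\pm s\bar v)\big].
\end{equation}
Put $k(t')=s-|t'-t|$, $I_+=(t,t+s]$ and $I_-=(t-s,t]$. Then
\[
z_{t\pm s}=z_t\pm sv_t+\int_{I_\pm}k\,dv,\qquad
\Delta\big(\tfrac12|z|^2\big)=\int_{I_-\cup I_+}k\,\big(|v|^2dt'+z\cdot dv\big).
\]
With $y_\pm=\nabla\phi_\pm(z_t\pm sv_t)\in\mathcal D$, convexity yields
\[
\phi_\pm(z_{t\pm s})\ge\phi_\pm(z_t\pm sv_t)+y_\pm\cdot\int_{I_\pm}k\,dv .
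\]
A Taylor expansion, together with \eqref{e:mom} and $\|z_{t\pm s}-z_t\|_{L^2}=\mathcal O(s)$, gives
\[
\E\big[\phi_\pm(z_t\pm sv_t)-\phi_\pm(z_t\pm s\bar v)\big]=\frac{s^2}2\,\E\tr\big(\nabla^2\phi_\pm(z_{t\pm s})\,\Theta\big)+\mathcal O(s^3).
\]
Combining these relations with \eqref{e:dm},
\[
\Delta w_\zeta\le\int_{I_-\cup I_+} k\,\E|v|^2dt'+\sum_\pm\E\int_{I_\pm}k\,(z-y_\pm)\cdot dv-\frac{s^2}2\sum_\pm\E\tr\big(\nabla^2\phi_\pm(z_{t\pm s})\Theta\big)+\mathcal O(s^3).
\]

At a collision, $dv$ is a negative multiple of $\nabla F(z)$, and $\nabla F(z)\cdot(z-y_\pm)\ge F(z)-F(y_\pm)\ge0$. So the collisions make a nonpositive contribution to the second term. As $\E y_\pm=\E_\nu z+\mathcal O(s)$, gravity contributes $-s^2S(\E\xi_t-\E_\nu\xi)+\mathcal O(s^3)$.

For the third term we use $\tr(A\Theta)\ge n+1+\log\det A+\log\det\Theta$ and \eqref{e:logdet}. Let $D_t^v$ be the relative entropy of $v_t$ given $z_t$ with respect to the standard Gaussian, averaged over $z_t$. Gaussians maximize entropy for a given covariance, so
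\[
\E|v_t|^2-(n+1)-\E\log\det\Theta\le2D^v_t .
\]
The functions $\E|v_t|^2$ and $\Ent(z_t+\zeta G)$ are bounded, so their translates converge in $L^1(dt)$ as $s\to0$. We conclude that, in the sense of distributions,
\[
w_\zeta''\le b_\zeta(t):=2D_t^v-S(\E\xi_t-\E_\nu\xi)+\Ent(z_t+\zeta G)-\Ent(\nu).
\]
The velocity $v_0$ is centred and independent of $z_0$, and $\|z_s-z_0-sv_0\|_{L^2}=o(s)$. Keeping the optimal coupling of time zero therefore gives $w_\zeta(s)\le w_\zeta(0)+o(s)$. Since $w_\zeta$ is continuous, it follows that
\[
w_\zeta(T)\le w_\zeta(0)+\int_0^T(T-t)\,b_\zeta(t)\,dt .
\]

As $\zeta\downarrow0$ we have $w_\zeta\to w$, and $\Ent(z_t+\zeta G)$ decreases to $\Ent(z_t)$. Hence $b_\zeta$ decreases to
\[
b_0(t)=2D_t^v-\KL(z_t|\tilde\nu)+\E F(z_t)-\log\tilde\nu(\mathcal D).
\]
By the chain rule, $\KL(z_t|\tilde\nu)=D_t+D_t^\xi$, where $D_t^\xi$ is the averaged relative entropy of $\xi_t$ given $x_t$. A direct computation gives $\E_{\tilde\nu}[e^{F/2}|x]=(\Lambda-1)/(\Lambda-2)$. The entropy inequality then shows that $\E F(z_t)\le2D^\xi_t+C\iota$. Finally, invariance of $\Pi$ implies $D_t+D_t^\xi+D_t^v\le D_0$. Thus
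\[
b_0(t)\le2D_t^v+D_t^\xi-D_t+C\iota\le2D_0-3D_t+C\iota .\qedhere
\]
\end{proof}

\subsection{Contraction}
We next bound $w(0)$. Let $q=|x|^2/(2\sigma^2)$ and $\xi'=\xi-q/S$. In the variables $(x,\xi')$, the measure $\nu$ has density proportional to $e^{-S\xi'-q}$ on the convex set $\{f\le S\xi'\le S-q\}$. On this set $0\le\xi'\le1$, and multiplying the density by $e^{-\xi'^2/2}$ makes it $\sigma^{-2}$-strongly log-concave. By the Bakry--\'Emery and Holley--Stroock theorems, it has log-Sobolev constant at most $e^{1/2}\sigma^2$.

The map back to $(x,\xi)$ is $2$-Lipschitz on this set, because $|\nabla q|\le\sqrt{2S}/\sigma\le S$. So $\nu$ has log-Sobolev constant at most $7\sigma^2$. By the Otto--Villani theorem, $\frac12\mathcal W_2^2(\rho,\nu)\le7\sigma^2\KL(\rho|\nu)$ for all $\rho$. These three theorems can be found in \cite{BGL}.

Take $\rho$ to be the law of $z_0$ conditioned on $\mathcal D$. The chain rule gives $\Prob(z_0\in\mathcal D)\KL(\rho|\nu)\le D_0$. We transport the remaining mass independently. By \eqref{e:mom} and the Cauchy--Schwarz inequality,
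\[
w(0)\le7\sigma^2D_0+C\sigma^2S\sqrt\iota .
\]
Now use Proposition \ref{P:vir} with $w(T)\ge0$ and $T=8\sigma$. For $C_0$ large,
\[
\frac2{T^2}\int_0^T(T-t)D_t\,dt\le\Big(\frac23+\frac{14}{192}\Big)D_0+CS\sqrt\iota\le\frac34D_0+\frac{\delta^2}4 .
\]
By convexity of relative entropy, this proves the contraction. The initial relative entropy is at most $S/8$, so the final one is at most $2\delta^2$. By Pinsker's inequality the final total variation error is at most $\delta$.

\subsection{Cost}\label{s:cost}
Let $\bar x$ be the centre of the unit ball on which $V\le S/2$. Then $F$ vanishes on the ball of radius $1/2$ about $\bar z=(\bar x,1)$. By convexity, $u\cdot(z-\bar z)\ge1/2$ at every collision. Along a path,
\[
\Big[v\cdot(z-\bar z)\Big]_0^T=\int_0^T\big(|v|^2-S(\xi-1)\big)dt-\sum_i(R_i'+R_i)\,u_i\cdot(z_{t_i}-\bar z).
\]
By \eqref{e:mom} this gives $\E\sum_i(R_i'+R_i)\le C\sigma S$. Each $R_i$ is independent of the past and has mean $\sqrt{\pi/2}$. Hence an iteration has at most $C\sigma S$ collisions in expectation.

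The same bound shows that $\E\sup_{t\le T}(|z_t|+|v_t|)\le C\sigma^2S$. We abandon the run if $|z|+|v|>(\sigma S/\delta)^{C}$ at the start of a flight. By Markov's inequality this has probability at most $\delta$ over all iterations.

It remains to simulate one flight. During a flight $x$ is affine and $\xi$ is concave in time. So $F(z_t)$ is convex, and the collision rate $\lambda(t)$ is nondecreasing. Evaluate $\lambda$ at the end of the remaining time interval, and let $J\ge2$ be the least power of two for which $J/T$ is at least this value. Then $\log J\le C\log(\sigma SL/\delta)$. Divide the interval into $J$ equal cells. On each cell, let $\bar\lambda$ be the least of $1/T,2/T,4/T,\dots,J/T$ which is at least the value of $\lambda$ at the right endpoint. This step function dominates $\lambda$, and binary search finds all of its jumps with $\mathcal O(\log^2J)$ queries.

We now sample the collision time exactly by thinning a Poisson process of rate $\bar\lambda$. We have $\bar\lambda\le2\lambda+1/T$ except on at most $1+\log_2J$ cells, and the integral of $\bar\lambda$ over any cell is at most one. The expected number of proposals up to the first collision is therefore $\mathcal O(\log J)$. Multiplying the cost of a flight by the numbers of flights and iterations completes the proof. \qed

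\section{Proof of Theorem \ref{T:mass}}

Write $\mu=\mu_Q$ and $\Gamma=\Gamma(Q)$, and let $\bar m$ and $\Sigma$ be the mean and covariance of $\mu$. The Hessian of $U+q_Q$ lies between $I$ and $2\kappa I$. The Cram\'er--Rao and Brascamp--Lieb inequalities give $(2\kappa)^{-1}I\preceq\Sigma\preceq I$. By \eqref{e:basic}, $\E e^{U/2}\le e^{2n}$ under both $\pi$ and $\mu$.

\subsection{Estimates for one probe}
Fix $P\succ0$. The optimality conditions for \eqref{e:prox} are
\[
g:=\nabla U(a)=-\nabla U(b),\qquad a-b=y-P^{-1}g .
\]
By the inverse function theorem, $g$ is a $C^1$ function of $y$ with derivative $H=H_P(y)$. Clearly $0\preceq H\preceq P$ and $H\preceq\kappa I$.

Let $\varrho=g\cdot(a-b)$, which is nonnegative since $\nabla U$ is monotone. Adding the tangent inequalities of $U$ at $a$ and at $b$ gives, for all $x$ and $x'$,
\begin{equation}\label{e:tangent}
|g\cdot(x-x')|+U(a)+U(b)\le\varrho+U(x)+U(x').
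\end{equation}
Now let $y$ be the probe \eqref{e:probe}. Put $\bar H=\E H$ and $\bar U=\frac1p\sum_i(U(X_i)+U(X_i'))$. By \eqref{e:tangent},
\[
\varrho=g\cdot y-|P^{-1/2}g|^2\le\tfrac12(\varrho+\bar U)+\tfrac14|G|^2 ,
\]
and therefore
\begin{equation}\label{e:rho}
\|\varrho\|_{L^2}\le Cn .
\end{equation}

The first proposition relates $\bar H$ to the level set $\mathcal L$.

\begin{proposition}\label{P:level}
We have
\[
\rad\big(2(P+14\bar H)^{-1}\big)\le C\sqrt\ell+\tfrac12\rad(P^{-1}),
\]
and $x^T\bar Hx\le C\beta\|x\|_P$ for every $x\in\mathcal L$.
\end{proposition}

\begin{proof}
Let $\mathsf h=P^{-1/2}\bar HP^{-1/2}$, so that $0\preceq\mathsf h\preceq I$. For $\theta\in B$, Gaussian integration by parts gives
\[
\E[(a-b)(\theta\cdot G)]=P^{-1/2}(I-\mathsf h)\theta .
\]
Let $\chi$ be $\theta\cdot G/t$ truncated to $[-1,1]$, where $t=C\sqrt\ell$. By \eqref{e:tangent} with $x=x'=0$, we have $\E[U(a)+U(b)]\le Cn\le\beta$. Jensen's inequality then shows that
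\[
\tfrac12\E[a+b]+\tfrac12\E[\chi(a-b)]=\E\Big[\frac{1+\chi}2a+\frac{1-\chi}2b\Big]\in\mathcal L .
\]
Also $\|a-b\|_{L^2}\le C\sqrt n$ by \eqref{e:basic}, so
\[
\big|t\,\E[\chi(a-b)]-P^{-1/2}(I-\mathsf h)\theta\big|\le C\sqrt n\,e^{-t^2/8}\le\kappa^{-1/2}.
\]
The point $\E[a+b]$ does not depend on $\theta$, and $\kappa^{-1/2}B\subset\mathcal L$. Hence $A=P^{-1/2}(I-\mathsf h)^2P^{-1/2}$ satisfies $\rad(A)\le2t+1$.

For $s\in[0,1]$ we have $2/(1+14s)\le8(1-s)^2+\frac14$, as one sees by treating $s\le\frac12$ and $s\ge\frac12$ separately. Thus $2(P+14\bar H)^{-1}\preceq8A+\frac14P^{-1}$, and \eqref{e:rad} gives the first claim.

For the second claim, integration by parts gives $x^T\bar Hx=\E[(g\cdot x)(P^{1/2}x\cdot G)]$. By \eqref{e:tangent}, $|g\cdot x|\le\varrho+\beta+n$. We conclude by \eqref{e:rho} and the Cauchy--Schwarz inequality.
\end{proof}

The second proposition relates $\bar H$ to $\mu$, and contains \eqref{e:key}. We now integrate by parts in the samples $X_i$. A single sample does this only up to an error, and the next sample is used to correct that error.

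\begin{proposition}\label{P:ibp}
We have $\tr(\Sigma\bar H)\le Cp^2n$. Moreover, for all $x,x'\in\R^n$ and $z=x-x'$,
\[
z^T\bar Hz\le Cp\,\omega\,|\Sigma^{-1/2}z|,\qquad\text{where }\omega=n+U(x)+U(x').
\]
\end{proposition}

\begin{proof}
Let $\hat X_i=\Sigma^{-1/2}(X_i-\bar m)$, let $\tau_i=\tau(\hat X_i)$ be the kernel of Proposition \ref{P:Stein}, and put $\alpha=1/161$. As a function of $\hat X_i$, the vector $g$ is Lipschitz with derivative $H\Sigma^{1/2}/(2p)$.

Let $\mathsf H=\Sigma^{1/2}H\Sigma^{1/2}\succeq0$. The Stein identity, \eqref{e:tangent} and \eqref{e:rho} give
\[
\E\tr(\tau_i\mathsf H)=2p\,\E[g\cdot(X_i-\bar m)]\le Cpn .
\]
Since $\tau_i\succeq0$, we have $\E e^{-\alpha\tau_i}\preceq I-\alpha\E\tau_i+\frac12\alpha^2\E\tau_i^2\preceq(1-\alpha/2)I$. By the matrix Laplace transform bound \cite{Tropp}, $\sum_i\tau_i\succeq I$ outside an event of probability at most $ne^\alpha(1-\alpha/2)^p\le1/\kappa$. On that event we use $\tr\mathsf H\le n\kappa$. Hence
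\[
\tr(\Sigma\bar H)\le\sum_i\E\tr(\tau_i\mathsf H)+n\le Cp^2n .
\]

For the second claim define
\[
e_0=\Sigma^{-1/2}z,\qquad e_i=(I-\alpha\tau_i)e_{i-1}.
\]
The vector $e_{i-1}$ is independent of $X_i$. Therefore
\[
\E|e_i|^2\le(1-2\alpha+161\alpha^2)\,\E|e_{i-1}|^2=(1-\alpha)\,\E|e_{i-1}|^2 .
\]
Write $e_0=\alpha\sum_i\tau_ie_{i-1}+e_p$, and apply the Stein identity in $\hat X_i$ to the $i$th term. This gives
\[
z^T\bar Hz=2p\,\E\Big[(g\cdot z)\,\alpha\sum_{i=1}^p\hat X_i\cdot e_{i-1}\Big]+\E\big[z^TH\Sigma^{1/2}e_p\big].
\]
The sum $\alpha\sum_i\hat X_i\cdot e_{i-1}$ is a martingale with second moment $\alpha^2\sum_i\E|e_{i-1}|^2\le|e_0|^2$. By \eqref{e:tangent} and \eqref{e:rho}, $\|g\cdot z\|_{L^2}\le C\omega$. So the first term is at most $Cp\,\omega|e_0|$. The second is at most $\kappa(1-\alpha)^{p/2}|z||e_0|\le C\omega|e_0|$, since $|z|\le C\sqrt\omega$ by \eqref{e:basic}.
\end{proof}

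The third proposition passes from $\mu$ to the target $\pi$.

\begin{proposition}\label{P:target}
We have $\E_\pi\big[(x-\bar m)^T\bar H(x-\bar m)\big]\le C'n\ell^2(1+\Gamma)$.
\end{proposition}

\begin{proof}
First note that $\KL(\pi|\mu)=\E_\pi q_Q+\log\E_\pi e^{-q_Q}\le\Gamma$. Let $\psi$ be $1$-Lipschitz for the norm $|\Sigma^{-1/2}\cdot|$, with $\E_\mu\psi=0$. The Poincar\'e inequality of Proposition \ref{P:Stein} implies $\E_\mu e^{\psi/C}\le C$, see \cite{BGL}. The entropy inequality then gives $\E_\pi\psi\le C(1+\Gamma)$. By Kantorovich duality, there is a coupling of $x\sim\pi$ and $x'\sim\mu$ for which $z=x-x'$ satisfies
\[
\E|\Sigma^{-1/2}z|\le C(1+\Gamma).
\]
Let $\omega$ be as in Proposition \ref{P:ibp}. We have $|\Sigma^{-1/2}z|\le C\sqrt{\kappa\omega}$, $\E\omega^3\le Cn^3$ and $\Prob(\omega>3\beta)\le2e^{2n-\beta/2}$. Splitting according to whether $\omega\le3\beta$,
\[
\E\big[\omega|\Sigma^{-1/2}z|\big]\le C\beta(1+\Gamma)+C\sqrt{\kappa n^3}\,e^{n-\beta/4}\le C\beta(1+\Gamma).
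\]
The quantity to be estimated is at most $2\tr(\Sigma\bar H)+2\E[z^T\bar Hz]$. By Proposition \ref{P:ibp}, this is at most $Cp^2n+Cp\beta(1+\Gamma)$.
\end{proof}

\subsection{Computing the matrices}\label{s:emp}
Suppose that $I\preceq P\preceq(1+14K\kappa)I$. The objective \eqref{e:prox} is then $1$-strongly convex on $\R^{2n}$, with Hessian at most $e^{C\ell}I$. Vaidya's method \cite{Vaidya} finds its minimizer to within $e^{-C\ell}$ with $\mathcal O(n\ell+n\log(1+|y|))$ queries. For a probe, the expected number is $\mathcal O(n\ell)$.

By Assumption \ref{A}, a further $\mathcal O(n)$ finite differences of gradients give $\nabla^2U(a)$ and $\nabla^2U(b)$ to within $e^{-C\ell}$. We symmetrize these estimates, truncate their eigenvalues to $[1,\kappa]$, and insert them into the formula for $H_P$. The result lies between $0$ and $\kappa I$, so every $P_k$ satisfies the bounds assumed above. Its error lies between $-P/(100K)$ and $P/(100K)$, because relative errors in the Hessians produce at most the same relative error in $H_P\preceq P$. There are $KN$ probes, which gives the stated numbers of samples and queries.

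Let $\bar H_k$ be the matrix $\bar H$ for $P=P_k$. Given $P_k$, the matrices $P_k^{-1/2}H_{P_k}(y_j)P_k^{-1/2}$ are independent and lie between $0$ and $I$. By the matrix Hoeffding inequality \cite{Tropp}, their average is within $1/(100K)$ of its mean, except with probability $2ne^{-N/(CK^2)}$. Hence, with probability at least $1-e^{-6\ell}$, for all $k<K$,
\begin{equation}\label{e:good}
(1+1/K)^{-1}(P_k+14\bar H_k)\preceq P_{k+1}\preceq(1+1/K)(P_k+14\bar H_k).
\end{equation}
On this event $P_K\preceq3(I+14\sum_k\bar H_k)$. Propositions \ref{P:ibp} and \ref{P:target}, together with \eqref{e:basic}, give
\begin{equation}\label{e:PK}
\E_\mu\|x-\bar m\|^2_{P_K}\le C'n\ell^3,\qquad\E_\pi\|x-\bar m\|_{P_K}^2\le C'n\ell^3(1+\Gamma).
\end{equation}
The sample $c$ is independent of $P_K$. By \eqref{e:basic} and Borell's lemma, outside a further event of probability $e^{-6\ell}$,
\begin{equation}\label{e:c}
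c\in\mathcal L,\qquad\|c-\bar m\|_{P_K}^2\le C'n\ell^5 .
\end{equation}
From now on we assume \eqref{e:good} and \eqref{e:c}.

\subsection{Contraction and admissibility}
By construction $Q^+\preceq r^2P_K$ and $\|c\|_{Q^+}\le r$. Hence $\|x\|_{Q^+}\le r\|x-c\|_{P_K}+r$. By \eqref{e:PK} and \eqref{e:c},
\[
\Gamma(Q^+)\le\frac{C'n\ell^6(1+\Gamma)}{\sigma^2}=\frac{C'}{C_2\ell^2}(1+\Gamma).
\]

It remains to check admissibility. The lower bound in \eqref{e:good} and Proposition \ref{P:level} give
\[
\rad(P_{k+1}^{-1})\le C\sqrt\ell+\tfrac12\rad(P_k^{-1}).
\]
As $\rad(I)\le\sqrt\kappa\le2^K$, we obtain $\rad(P_K^{-1})\le C\sqrt\ell$. Since $0$ and $c$ lie in $\mathcal L$, we have $\rad(cc^T)\le2$. By \eqref{e:rad} and the choice of $r$, $\rad((Q^+)^{-1})\le1$. So $\mathcal L$ contains a unit ball of $\|\cdot\|_{Q^+}$.

For $x\in\mathcal L$, the upper bound in \eqref{e:good} and Proposition \ref{P:level} give
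\[
\|x\|_{P_{k+1}}\le(1+1/K)(\|x\|_{P_k}+C\beta).
\]
Since $|x|^2\le8\beta$, it follows that $\|x\|_{P_K}\le CK\beta$. Thus $q_{Q^+}\le C'n^2\ell^5/\sigma^2\le\beta$ on $\mathcal L$, and $U+q_{Q^+}\le2\beta$ on the unit ball found above. Finally,
\[
(Q^+)^{-1}\preceq(1+|c|^2)I\preceq9\beta I,\qquad Q^+\preceq r^2(1+14K\kappa)I\preceq\kappa\sigma^2I .
\]
Hence $Q^+$ is admissible. \qed

\section{Proof of Theorem \ref{T:main}}\label{s:main}

Suppose first that all samples of $\mu_Q$ are exact. Let $\vartheta=C'/(C_2\ell^2)\le1/2$ be the factor in Theorem \ref{T:mass}. The initial matrix is admissible, and $\Gamma(\kappa I)\le\kappa$ by \eqref{e:basic}. All $K$ updates succeed except with probability $Ke^{-5\ell}\le\varepsilon/10$. The final matrix then satisfies
\[
\Gamma(Q)\le2\vartheta+\vartheta^K\kappa\le3\vartheta .
\]
By Borell's lemma, $\pi(q_Q>1)\le2e^{-1/(C\sqrt\vartheta)}\le\varepsilon/10$ for $C_2$ large. An accepted point has law proportional to $\min\{1,e^{1-q_Q}\}\,\pi$, which is therefore within $\varepsilon/10$ of $\pi$. Each attempt is accepted with probability at least $1/e$, so all $p$ attempts are rejected with probability at most $\varepsilon/10$.

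Now let the samples come from the collision integrator. For admissible $Q$, the potential $U+q_Q$ satisfies \eqref{e:V} in the coordinates $Q^{1/2}x$, with $L=9\beta\kappa+1$. For $C_3$ large, the remaining hypotheses of Theorem \ref{T:kin} hold as well. One sample thus has error at most $2\delta$ and expected cost at most $C\sigma S\ell^3\le Cn^{3/2}\ell^8$.

At most $C'\ell^6$ samples are drawn. We couple each of them to an exact sample, conditionally on the past. For $C_2$ large, the probability that a coupling or an update fails is at most $\varepsilon/5$. The expected number of queries made up to the first failure, or to the end if there is none, is at most $\mathcal N:=Cn^{3/2}\ell^{14}$.

We cap the total number of queries at $10\mathcal N/\varepsilon$. The queries made after a failure then add at most $2\mathcal N$ to the expectation. By Markov's inequality, the probability that the cap is reached without a failure is at most $\varepsilon/10$. The errors listed above sum to less than $\varepsilon$. \qed

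\section{Bayesian Logistic Regression}

Consider the model used in the experiments of \cite{LPW}. With features $d_1,\dots,d_{N_0}\in\R^n$, labels $y_j\in\{-1,1\}$ and a Gaussian prior of variance $s^2$, the potential is
\[
U(x)=\frac{|x|^2}{2s^2}+\sum_{j=1}^{N_0}\log\big(1+e^{-y_jd_j\cdot x}\big).
\]
Assumption \ref{A} holds with $m=s^{-2}$, $M=s^{-2}+\frac14\sum_j|d_j|^2$ and $M_1=\sum_j|d_j|^3$. One query is one pass through the data. By Theorem \ref{T:main}, the posterior can be sampled with $\Ot(n^{3/2})$ passes. The number of passes depends only polylogarithmically on the size of the data set, the scale of the features and the prior variance. This includes linearly separable data with a very weak prior, for which the posterior resembles a Gaussian restricted to a polyhedral cone.

\section{Conclusion}

We have shown that smooth log-concave densities can be sampled with $\Ot(n^{3/2})$ gradient evaluations, with only logarithmic dependence on their conditioning. The saving comes from replacing covariance estimation by a mass matrix which can be learned from polylogarithmically many samples.

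Two questions remain. The first is whether the exponent $3/2$ can be lowered to one, as in optimization. We lose a factor $\sqrt n$ because we control only the trace of the second moment of $\pi$ in the learned norm, and not its largest eigenvalue. The second is whether the continuity assumption on the Hessian can be removed. Theorem \ref{T:kin} and Propositions \ref{P:level}--\ref{P:target} do not use it, so it would suffice to estimate $\bar H$ by other means.

\end{document}
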